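\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\B}{\mathbf B}
\newcommand{\Sph}{\mathbf S}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title[Explicit Euclidean sections and stable recovery]{On explicit Euclidean sections of $\ell_1$ and stable recovery from clipped, folded and phaseless measurements}
\author{Claude}
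\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\vp>0$ we construct, in deterministic polynomial time, an embedding of $\ell_2^n$ into $\ell_1^m$ with distortion $O(\vp^{-1/2})$ and $m=O_\vp(n(\log n)^\vp)$. The best previous explicit embeddings of bounded distortion, which go back to Indyk, have $m=n\,2^{O((\log\log n)^2)}$. As a consequence, we obtain explicit frames of $O_\vp(n(\log n)^\vp)$ vectors which do declipping, unfolding and phase retrieval with \emph{dimension-free} stability constants. For declipping and unfolding, both the stability constant and the number of vectors have the optimal dependence on the threshold $\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

In many recovery problems, a vector $u$ is observed only after a non-linear function has been applied to each of its coefficients $\langle x_i,u\rangle$, $1\le i\le m$. In \emph{phase retrieval} this function is the modulus. In \emph{declipping} \cite{AFGJR} and in \emph{unlimited sampling} \cite{BKR} it models a sensor with range $[-\lambda,\lambda]$, and is given respectively by
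\[
\Phi_\lambda(s)=\max\{-\lambda,\min\{s,\lambda\}\},\qquad
\mathcal M_\lambda(s)=s-2\lambda\Big\lfloor \frac{s}{2\lambda}+\frac12\Big\rfloor .
\]

For \emph{random} measurement vectors, the stability of these problems is well understood. A number of vectors proportional to the dimension $n$ gives a stability constant independent of $n$. For phase retrieval we refer to \cite{CL,EM}. For clipped and folded measurements this was proved by Abdalla, Freeman, Ramos and Taylor \cite{AFRT}, who also found that the optimal constants on the unit ball $\B_{\R^n}$ are of order $\lambda^{3/2}$ and $\lambda$. As they point out, no deterministic construction is known to match the random ones in phase retrieval, and explicit frames for declipping are likewise hard to find. This leads to the following questions.

\begin{enumerate}
\item[(I)] How few \emph{explicit} vectors suffice for recovery with a stability constant that does not depend on the dimension?
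\item[(II)] Can explicit vectors also attain the optimal dependence on $\lambda$?
\end{enumerate}

Throughout, a matrix is \emph{explicit} if a deterministic algorithm computes its entries in time polynomial in its size and in the number of digits requested. The threshold $\lambda$ is rational, logarithms are in base $2$, and $c,C$ denote positive absolute constants which may change from line to line.

\subsection{Explicit Euclidean sections of $\ell_1$}
Behind (I) lies a classical problem. Stable declipping forces every unit vector to have coefficients of constant size on a constant proportion of the frame. Such a frame gives an embedding of Euclidean space into $\ell_1^m$ with bounded distortion (see Remark \ref{rmk:converse}). By the theorems of Kashin \cite{Ka} and Figiel, Lindenstrauss and Milman \cite{FLM}, random embeddings of $\ell_2^n$ achieve this with $m=O(n)$. The problem of finding explicit ones appears in \cite[Section 2.2]{JS}, \cite[Problem 8]{Mi} and \cite[Section 4]{Sz}, and it is still open; see \cite{Bh} for a recent account.

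Rudin's work \cite{Ru} gives bounded distortion with $m=O(n^2)$. Indyk \cite{In} obtained distortion $1+o(1)$ with $m=n\,2^{(\log\log n)^{O(1)}}$, where the last exponent may be taken to be $O((\log\log n)^2)$; see also \cite{FHS}. Guruswami, Lee and Razborov \cite{GLR} reached $m=(1+o(1))n$, but with distortion $(\log n)^{O(\log\log\log n)}$. With $n^\gamma$ random bits, for any fixed $\gamma>0$, one can have both $m=O(n)$ and bounded distortion \cite{GLW,IS}.

Our main result shows that bounded distortion can be achieved deterministically with a redundancy $m/n$ below any prescribed power of $\log n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $\vp\in(0,1)$ there is $C_\vp$ such that, for each $n\ge2$, there are explicit vectors $f_1,\dots,f_m\in\R^n$, with $m\le C_\vp\, n(\log n)^\vp$, which satisfy for all $u\in\R^n$
\begin{equation}\label{eq:main}
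\frac1m\sum_{i=1}^m\langle f_i,u\rangle^2=\|u\|_2^2,
\qquad
\#\big\{i:\ |\langle f_i,u\rangle|\ge c\sqrt\vp\,\|u\|_2\big\}\ge\frac m{288}.
\end{equation}
In particular,
\[
\frac{c\sqrt\vp}{288}\,\|u\|_2\le\frac1m\sum_{i=1}^m|\langle f_i,u\rangle|\le\|u\|_2 ,
\]
so that $\ell_2^n$ embeds explicitly into $\ell_1^m$ with distortion $O(\vp^{-1/2})$.
\end{theorem}

We stress that Theorem \ref{thm:main} does not reach $m=O(n)$, and that its distortion is bounded rather than close to $1$.

Let us describe the proof. As in \cite{In,GLR}, we sort the ways in which a vector can be concentrated into about $\log\log n$ scales. Each scale is excluded by local linear constraints, as in \cite{GLR}, on blocks supplied by an extractor, as in \cite{In}. In those works every scale costs a large factor, in the dimension or in the distortion. Here every scale costs a factor $1-a$ in the dimension, where $a$ is a small constant, and the total distortion is $O(a^{-1/2})$ regardless of the number of scales.

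Two ideas make this possible. First, our constraints are matrix-valued Walsh multipliers, and different scales act on different tensor factors. They therefore \emph{commute}, and the relative dimensions of their kernels multiply. A large subspace survives, although the constraints far outnumber the coordinates. Second, a piece of a vector which is concentrated at one scale forces the vector to correlate with a certain flat function. We prove that the flat functions coming from distant scales are \emph{almost orthogonal} (Lemma \ref{lem:orth}), so that losses do not accumulate.

\subsection{Explicit declipping and unlimited sampling}
Theorem \ref{thm:main} answers (I) up to the factor $(\log n)^\vp$, and it gives a positive answer to (II).

\begin{theorem}\label{thm:clip}
Let $\vp\in(0,1)$, $\lambda\in(0,1]$ and $n\ge2$. There are explicit vectors $x_1,\dots,x_m\in\sqrt n\,\Sph^{n-1}$, with $m\le C_\vp\lambda^{-1}n(\log n)^\vp$, such that for all $u,v\in\B_{\R^n}$,
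\[
\Big(\frac1m\sum_{i=1}^m|\Phi_\lambda(\langle x_i,u\rangle)-\Phi_\lambda(\langle x_i,v\rangle)|^2\Big)^{1/2}\ge c\sqrt\vp\,\lambda^{3/2}\|u-v\|_2 .
\]
\end{theorem}

\begin{theorem}\label{thm:fold}
Let $\vp\in(0,1)$, $\lambda\in(0,1]$ and $n\ge2$. There are explicit vectors $x_1,\dots,x_m\in\sqrt n\,\Sph^{n-1}$, with $m\le C_\vp\, n(\log n)^\vp$, such that for all $u,v\in\B_{\R^n}$,
\[
\Big(\frac1m\sum_{i=1}^m|\mathcal M_\lambda(\langle x_i,u\rangle)-\mathcal M_\lambda(\langle x_i,v\rangle)|^2\Big)^{1/2}\ge c\sqrt\vp\,\lambda\|u-v\|_2 .
\]
\end{theorem}

By \cite{AFRT}, no vectors in $\sqrt n\,\Sph^{n-1}$ can improve on the factors $\lambda^{3/2}$ and $\lambda$. The factor $\lambda^{-1}$ in the number of clipped measurements is also necessary (Remark \ref{rmk:lambda}). The sample bounds of \cite[Theorems 1.7 and 1.9]{AFRT} for random vectors contain a further factor $\log(1/\lambda)$, which is absent here.

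\subsection{Explicit phase retrieval}
Our last result is the corresponding statement for phaseless measurements, over either field.

\begin{theorem}\label{thm:phase}
Let $\vp\in(0,1)$, $n\ge2$ and $\mathbf K\in\{\R,\C\}$. There are explicit vectors $x_1,\dots,x_m\in\mathbf K^n$, with $m\le C_\vp\, n(\log n)^\vp$, such that for all $u,v\in\mathbf K^n$,
\[
C_\vp^{-1}D(u,v)\le\Big(\frac1m\sum_{i=1}^m\big||\langle x_i,u\rangle|-|\langle x_i,v\rangle|\big|^2\Big)^{1/2}\le C_\vp D(u,v),
\]
where $D(u,v)=\min\{\|u-\omega v\|_2:\omega\in\mathbf K,\ |\omega|=1\}$.
\end{theorem}

The rest of the paper is arranged as follows. Section \ref{sec:prelim} states the tools that we borrow from the theory of pseudorandomness. Section \ref{sec:core} contains the main construction, and Section \ref{sec:sections} deduces Theorem \ref{thm:main} from it. Theorems \ref{thm:clip}, \ref{thm:fold} and \ref{thm:phase} are proved in Section \ref{sec:recovery}.

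\section{Preliminaries}\label{sec:prelim}

\subsection{Limited independence and moment inequalities}
By evaluating a random polynomial of degree less than $q$ over a field of characteristic two, one obtains $Z$ uniform, $q$-wise independent elements of $\F_2^l$ on an explicit sample space of size at most $(2\max\{Z,2^l\})^q$. The case $l=1$ gives $q$-wise independent signs. We combine this with Bonami's inequality.

\begin{proposition}[Theorem 9.21 in \cite{OD}]\label{prop:bonami}
Let $q$ be an even integer and let $F$ be a multilinear polynomial of degree $k$ in $qk$-wise independent uniform signs. Then $\|F\|_q\le q^{k/2}\|F\|_2$.
\end{proposition}

The usual statement assumes full independence, but both sides only involve moments of order at most $qk$.

\subsection{Linear extractors and expanders}
We use Trevisan's extractor \cite{Tr} in the version of Raz, Reingold and Vadhan \cite{RRV}. Its linearity, which is essential for us, is recorded for instance in \cite{CDS}.

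\begin{proposition}[Linear strong extractors \cite{RRV}]\label{prop:ext}
Let $\delta\in(0,1/2)$, and let $\ell,k,\nu$ be integers with $k\le\nu$ and $1\le\ell\le k-C\log^3(\nu/\delta)$. There is an explicit list of $2^D$ linear maps $\mathrm{Ext}_s:\F_2^\nu\to\F_2^\ell$, with $D\le C\log^3(\nu/\delta)$, for which the following holds. If a random element $X$ of $\F_2^\nu$ takes each value with probability at most $2^{-k}$, then the total variation distance from $\mathrm{Ext}_s(X)$ to the uniform distribution is at most $\delta$ on average over $s$.
\end{proposition}

\begin{proposition}[Expanders]\label{prop:exp}
For every perfect square $M$ and every integer $d\ge1$ there is an explicit $d$-regular bipartite multigraph, with $M$ vertices on each side, for which the following holds. If $R$ is a set of right vertices and $\pi_R(v)$ is the proportion of the edges at the left vertex $v$ which end in $R$, then
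\[
\sum_v\big(\pi_R(v)-|R|/M\big)^2\le Cd^{-c}\,|R| .
\]
\end{proposition}

\begin{proof}
The Margulis--Gabber--Galil graph on $M$ vertices is $8$-regular, and its non-trivial eigenvalues have modulus at most $5\sqrt2$ \cite[Theorem 8.2]{HLW}. Take the $j$-th power of its adjacency matrix, where $j$ is maximal with $8^j\le\sqrt d$. Multiply it by $\lfloor d/8^j\rfloor$ and add a multiple of the identity to make the row sums equal to $d$. After division by $d$, this matrix has norm at most $(5\sqrt2/8)^j+d^{-1/2}$ on vectors of mean zero.
\end{proof}

\section{Spread subspaces from commuting constraints}\label{sec:core}

In this section $\nu$ is an integer larger than an absolute constant, and $a\in[1/\nu,1/2]$ is a power of two. Let $G=\F_2^\nu$, with its uniform probability measure $\mu$. We set
\[
\kappa=\lceil(\log\nu)^4\rceil,\qquad b=2^\kappa,\qquad L=b^4,\qquad p=b/L,\qquad t=a/p .
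\]
The scales are given by $\Delta_i=1.01^i(\log\nu)^5$. Let $r\le C\log\nu$ be the least integer with $\Delta_r\ge\nu$, and for $0\le i<r$ put
\[
\theta_i=\min\{\nu,\lceil1.03\Delta_i\rceil\},\qquad d_i=2^{\theta_i},\qquad k_i=2^{\Delta_i/10}.
\]
Thus $2^{\Delta_i}\le d_i\le2\cdot2^{1.03\Delta_i}$. We work with functions from $G$ to $\HH=(\R^L)^{\otimes r}$, whose factors are numbered $0,\dots,r-1$. We write $|\cdot|$ for the norm of $\HH$ and $\|\cdot\|_q$ for the norm of $L^q(\mu;\HH)$.

We call a quantity \emph{negligible} if its modulus is at most $L^C2^{-c\Delta_0}$. Since $\log L=o(\Delta_0)$, such a quantity is smaller than any fixed negative power of $L$ once $\nu$ is large. Note that $\nu,r,t,1/a$ and $1/p$ are all at most $L$.

\begin{proposition}\label{prop:core}
In time $2^{O(\nu)}$ one can compute a rational basis of a subspace $E\subseteq L^2(\mu;\HH)$ such that $\dim E\ge(1-a)^r\,2^\nu L^r$ and
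\[
\big\|x\,\one_{\{|x|^2\le2^{\Delta_0}\}}\big\|_2\ge c\sqrt a\qquad\text{for all $x\in E$ with $\|x\|_2=1$.}
\]
\end{proposition}

\subsection{Three auxiliary constructions}
All objects in this subsection are computed in time $2^{O(\nu)}$. The symbol $\avg_s$ denotes the average over $1\le s\le t$. We begin with the blocks on which the constraints will act. Linear hashing has been combined with the Walsh transform before, for a different purpose, in \cite{CI}.

\begin{lemma}\label{lem:blocks}
For each $0\le i<r$ one can compute subspaces $H_{i,1},\dots,H_{i,t}$ of $G$, of dimension $\theta_i$, with the following property. If $B_s$ is a union of cosets of $H_{i,s}$ with $\mu(B_s)\le1/\nu$ for every $s$, then every $F:G\to[0,\infty)$ satisfies
\[
\avg_s\int_{B_s}F\,d\mu\le\frac3\nu\Big(\int F\,d\mu+2^{-1.025\Delta_i}\|F\|_\infty\Big).
\]
\end{lemma}

\begin{proof}
If $\theta_i=\nu$, the sets $B_s$ are empty. Otherwise, apply Proposition \ref{prop:ext} with $\delta=1/\nu$, $\ell=\nu-\theta_i$ and $k=\lfloor\nu-1.025\Delta_i-1\rfloor$. This is allowed because $k-\ell\ge0.005\Delta_i-2$. Since $2^D$ divides $t$, we may repeat the maps equally often to obtain $t$ of them. A map which is not surjective has error at least $1/2$ on every source, so replacing all such maps by a fixed surjection at most doubles the average error. Let $H_{i,s}$ be the kernel of the $s$-th map.

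For $F\neq0$, let $X$ have density proportional to $F+2^{-1.025\Delta_i}\|F\|_\infty$. This density is at most $2^{1.025\Delta_i+1}$, so $X$ takes each value with probability at most $2^{-k}$. The set $B_s$ is the preimage of a subset of $\F_2^\ell$ of measure at most $1/\nu$. Hence $\avg_s\mathbb P(X\in B_s)\le3/\nu$, and the claim follows.
\end{proof}

For a subspace $H\subseteq G$, let $\E_H$ be the operator which averages over the cosets of $H$. These operators commute with each other. A \emph{multiplier} is an operator which multiplies the Walsh coefficient $\hat z(\xi)\in\HH$ by a scalar or a matrix, called its symbol. If the symbol depends only on the restriction $\xi|_H\in\widehat H$, then the multiplier is convolution with a kernel supported on $H$, and so it acts on each coset of $H$ separately.

\begin{lemma}\label{lem:labels}
Let $H\subseteq G$ be a subspace with $d=|H|\ge2^{\Delta_0}$. One can compute a map $\sigma:\widehat H\to\F_2^{4\kappa}$ with the following property. For every non-zero $\gamma\in\F_2^{4\kappa}$, the multiplier $U_\gamma$ with symbol $(-1)^{\gamma\cdot\sigma(\xi|_H)}$ satisfies
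\[
\E_H|U_\gamma z|^4\le6\,(\E_H|z|^2)^2
\]
whenever $z:G\to\HH$ has at most $d^{1/10}$ non-zero values on each coset of $H$.
\end{lemma}

\begin{proof}
We may work on a single coset, which we identify with $H$. Write $\varphi=(-1)^{\gamma\cdot\sigma}$. Then $U_\gamma z(g)=\sum_hK(g+h)z(h)$, where $K(h)=d^{-1}\sum_{\xi\in\widehat H}\varphi(\xi)(-1)^{\xi\cdot h}$. Define
\[
\Gamma(h_1,\dots,h_4)=d\sum_{g\in H}\prod_{l=1}^4K(g+h_l)
=d^{-2}\sum_{\xi_1+\dots+\xi_4=0}\ \prod_{l=1}^4\varphi(\xi_l)(-1)^{\xi_l\cdot h_l}.
\]
In the last sum, the $\xi_l$ are either equal in pairs or all distinct. The terms of the first kind add up to the number of ways of splitting $h_1,\dots,h_4$ into two equal pairs, with an error of at most $2/d$. The terms of the second kind form a multilinear polynomial $\Gamma'$ of degree $4$ in the values of $\varphi$.

Let the values of $\sigma$ be uniform and $96$-wise independent. Then $\Gamma'$ has second moment at most $24/d$, and Proposition \ref{prop:bonami} with $q=24$ gives $\mathbb P(|\Gamma'|>d^{-1/4})\le Cd^{-6}$. There are at most $Ld^4\le d^5$ choices of $\gamma,h_1,\dots,h_4$. Searching the sample space, which has size $d^{O(1)}$, we find $\sigma$ with $|\Gamma'|\le d^{-1/4}$ for all of them.

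For scalar $z$ with at most $d^{1/10}$ non-zero values, it follows from Cauchy--Schwarz that
\[
\E_H|U_\gamma z|^4\le\frac3{d^2}\Big(\sum_hz(h)^2\Big)^2+\frac{3d^{-1/4}}{d^2}\Big(\sum_h|z(h)|\Big)^4\le6(\E_H|z|^2)^2 .
\]
For vector-valued $z$, write $|U_\gamma z|^2$ as a sum over coordinates and use the triangle inequality in $L^2$.
\end{proof}

Index the coordinates of $\R^L$ by $\alpha\in\F_2^{4\kappa}$. For $\sigma\in\F_2^{4\kappa}$, let $D_\sigma$ be the diagonal matrix with entries $(-1)^{\alpha\cdot\sigma}$. The next proof uses the barrier method of Batson, Spielman and Srivastava \cite{BSS}, run for all frequencies at once.

\begin{lemma}\label{lem:bessel}
Given maps $\sigma_1,\dots,\sigma_t:\widehat G\to\F_2^{4\kappa}$, one can compute $L\times b$ matrices $V_1,\dots,V_t$ with entries $\pm L^{-1/2}$ such that
\[
\sum_{s=1}^tD_{\sigma_s(\xi)}V_sV_s^*D_{\sigma_s(\xi)}\preceq7I\qquad\text{for every }\xi\in\widehat G .
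\]
\end{lemma}

\begin{proof}
Let $X_s(\xi)$ be the sum of the first $s$ terms, and let $\beta_s=4+6ps$. We choose the matrices one at a time so that, for every $\xi$,
\begin{equation}\label{eq:barrier}
X_s(\xi)\prec\beta_sI,\qquad\tr\,(\beta_sI-X_s(\xi))^{-2}\le L/16 .
\end{equation}
This holds for $s=0$, and it suffices because $\beta_t=4+6a\le7$.

Assume \eqref{eq:barrier} for $s-1$, and put $W=(\beta_sI-X_{s-1}(\xi))^{-1}$. The convexity of $y\mapsto y^{-2}$ gives
\begin{equation}\label{eq:slack}
\tr W^2+12p\tr W^3\le L/16 .
\end{equation}
In particular $\tr W\le L/4$. Suppose that $A=D_{\sigma_s(\xi)}V_s$ satisfies
\begin{equation}\label{eq:good}
\|A^*WA\|\le1/2,\qquad\tr(A^*W^3A)\le2p\tr W^3 .
\end{equation}
Then $\beta_sI-X_s(\xi)=W^{-1}-AA^*$ is positive definite. Its inverse is $W+Y$, where
\[
0\preceq Y=WA(I-A^*WA)^{-1}A^*W\preceq2WAA^*W\preceq W .
\]
Therefore
\[
\tr(W+Y)^2\le\tr W^2+3\tr(WY)\le\tr W^2+6\tr(A^*W^3A),
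\]
and \eqref{eq:barrier} follows from \eqref{eq:slack} and \eqref{eq:good}.

It remains to arrange \eqref{eq:good} for all $\xi$. Let $q=2\lceil4\nu/\kappa\rceil$, and let the signs in $V_s$ be $2q$-wise independent. Each entry of $A^*WA-L^{-1}(\tr W)I$ is a multilinear quadratic polynomial in the signs, with $L^2$ norm at most $\sqrt2\,L^{-1}(\tr W^2)^{1/2}\le b^{-2}$. The first inequality in \eqref{eq:good} holds if all these entries have modulus at most $1/(4b)$. Similarly, $\tr(A^*W^3A)-p\tr W^3$ is a multilinear quadratic polynomial with $L^2$ norm at most $\sqrt{2/b}\,p\tr W^3$.

By Proposition \ref{prop:bonami} and Markov's inequality, each of these $b^2+1$ conditions fails, for a given $\xi$, with probability at most $(4q/\sqrt b)^q\le b^{-q/4}\le2^{-2\nu}$. Hence some point of the sample space satisfies all of them for all $\xi$. The sample space has size at most $(2Lb)^{2q}=2^{O(\nu)}$, and the conditions can be checked in rational arithmetic.
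\end{proof}

\subsection{The subspace and its test functions}
For each $i$ and $s$, let $\sigma_{i,s}$ be the map that Lemma \ref{lem:labels} gives for $H_{i,s}$, regarded as a function on $\widehat G$. For each $i$, let $V_{i,1},\dots,V_{i,t}$ be the matrices that Lemma \ref{lem:bessel} gives for $\sigma_{i,1},\dots,\sigma_{i,t}$. Let $Q_{i,s}$ be the multiplier whose symbol acts as
\[
D_{\sigma_{i,s}(\xi)}V_{i,s}V_{i,s}^*D_{\sigma_{i,s}(\xi)}
\]
on the $i$-th factor of $\HH$, and as the identity on the other factors. We define
\[
E=\bigcap_{i,s}\ker Q_{i,s}.
\]
At each frequency, the common kernel of the symbols is a tensor product of $r$ subspaces of $\R^L$, each of dimension at least $L-tb=(1-a)L$. This proves the dimension bound in Proposition \ref{prop:core}. A basis of $E$ is found by rational linear algebra.

Write $\E_{i,s}$ for $\E_{H_{i,s}}$. The operators $Q_{i,s}$ are positive semidefinite, and $Q_{i,s}$ commutes with $Q_{j,\tau}$ when $i\neq j$. By Lemma \ref{lem:bessel}, and because $Q_{i,s}$ acts on each coset separately, we have
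\begin{equation}\label{eq:bessel}
\sum_sQ_{i,s}\preceq7I,\qquad\E_{i,s}|Q_{i,s}h|^2\le49\,\E_{i,s}|h|^2\quad\text{for all }h .
\end{equation}

Call a set \emph{$(i,s)$-sparse} if it has at most $k_i$ points in each coset of $H_{i,s}$, and use the same term for functions supported on such a set. The diagonal entries of $V_{i,s}V_{i,s}^*$ equal $p$. Grouping the other entries $(\alpha,\alpha')$ according to $\gamma=\alpha+\alpha'$, we get $Q_{i,s}-pI=\sum_{\gamma\ne0}Y_\gamma U_\gamma$, with constant matrices $Y_\gamma$ of norm at most $1$. Lemma \ref{lem:labels} thus gives, for $(i,s)$-sparse $z$,
\begin{equation}\label{eq:L4}
\E_{i,s}|(Q_{i,s}-pI)z|^4\le6L^4(\E_{i,s}|z|^2)^2 .
\end{equation}
By H\"older's inequality on each coset, such a $z$ satisfies
\[
\langle(Q_{i,s}-pI)z,z\rangle\le2L(k_i/d_i)^{1/4}\|z\|_2^2\le p\|z\|_2^2 .
\]
In other words, $\|Q_{i,s}^{1/2}\one_B\|^2\le2p$ for each $(i,s)$-sparse set $B$. For $(i,s)$-sparse $z$ and $B$, and for arbitrary $h$, we conclude that
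\begin{equation}\label{eq:rip}
\langle Q_{i,s}z,z\rangle\le2p\|z\|_2^2,\qquad\|\one_BQ_{i,s}h\|_2^2\le2p\,\langle Q_{i,s}h,h\rangle .
\end{equation}

For a family $\mathbf z=(z_s)_{s=1}^t$ of functions, put $\|\mathbf z\|^2=\avg_s\|z_s\|_2^2$ and
\[
R_i\mathbf z=\avg_sz_s-\frac1a\sum_sQ_{i,s}z_s=-\frac1a\sum_s(Q_{i,s}-pI)z_s .
\]
The next lemma says that $R_i$ replaces sparse test functions by a flat one, without changing their action on $E$.

\begin{lemma}\label{lem:test}
Suppose that $z_s$ is $(i,s)$-sparse for every $s$. Then:
\begin{enumerate}
\item[\emph{(I)}] $\langle x,R_i\mathbf z\rangle=\avg_s\langle x,z_s\rangle$ for all $x\in E$;
\item[\emph{(II)}] $\|R_i\mathbf z\|_2\le5a^{-1/2}\|\mathbf z\|$;
\item[\emph{(III)}] if $\E_{i,s}|z_s|^2\le M$ everywhere for all $s$, then $\|R_i\mathbf z\|_4\le2L^2M^{1/4}\|\mathbf z\|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (I) holds because $Q_{i,s}x=0$. Cauchy--Schwarz, \eqref{eq:bessel} and \eqref{eq:rip} give
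\[
\Big\|\sum_sQ_{i,s}z_s\Big\|_2^2\le7\sum_s\langle Q_{i,s}z_s,z_s\rangle\le14a\|\mathbf z\|^2,
\]
which implies (II). For (III), note that $\|(Q_{i,s}-pI)z_s\|_4^4\le6L^4M\|z_s\|_2^2$ by \eqref{eq:L4}. Now use the triangle inequality and $t/a\le L$.
\end{proof}

\subsection{Almost orthogonality of distant scales}
Fix $x\in E$ with $\|x\|_2=1$. Since $|x|^2\le2^\nu$, we can write $x=x_\flat+\sum_{i<r}y_i$, where
\[
x_\flat=x\,\one_{\{|x|^2\le2^{\Delta_0}\}},\qquad y_i=x\,\one_{\{2^{\Delta_i}<|x|^2\le2^{\Delta_{i+1}}\}} .
\]
For each $s$ we discard the cosets on which $y_i$ is too heavy, and set
\[
y_{i,s}=y_i\,\one_{\{\E_{i,s}|y_i|^2\le\nu\}},\qquad e_{i,s}=y_i-y_{i,s},\qquad w_i=R_i\big((y_{i,s})_s\big).
\]
By Markov's inequality, the discarded set has measure at most $1/\nu$. As $|y_i|^2\le2^{1.01\Delta_i}$, Lemma \ref{lem:blocks} yields
\begin{equation}\label{eq:discard}
\avg_s\|e_{i,s}\|_2^2\le6/\nu .
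\end{equation}
The number of non-zero values of $y_{i,s}$ on a coset of $H_{i,s}$ is at most
\begin{equation}\label{eq:count}
\nu d_i2^{-\Delta_i}\le2^{0.04\Delta_i}.
\end{equation}
Thus Lemma \ref{lem:test} applies, and it gives
\begin{equation}\label{eq:w}
\langle x,w_i\rangle\ge\|y_i\|_2^2-6/\nu,\qquad\|w_i\|_2\le5a^{-1/2}\|y_i\|_2,\qquad\|w_i\|_4\le L^3 .
\end{equation}
Adding the $w_i$ by the triangle inequality would lose a factor $\sqrt r$. The following lemma removes this loss.

\begin{lemma}\label{lem:orth}
If $i\ge j+500$, then $|\langle w_i,w_j\rangle|\le C/(a\sqrt\nu)$.
\end{lemma}

\begin{proof}
The assumption gives $\Delta_i\ge144\Delta_j$, and hence $d_j\le2^{0.01\Delta_i}$. We use the index $s$ at scale $i$ and the index $\tau$ at scale $j$. By definition,
\begin{equation}\label{eq:expand}
\langle w_i,w_j\rangle=\avg_\tau\langle w_i,y_{j,\tau}\rangle-\frac1a\sum_\tau\langle Q_{j,\tau}w_i,y_{j,\tau}\rangle .
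\end{equation}
We have $\|y_{j,\tau}\|_2\le1$, and the support of $y_{j,\tau}$ has measure at most $2^{-\Delta_j}$. Therefore
\begin{equation}\label{eq:holder}
|\langle h,y_{j,\tau}\rangle|\le2^{-\Delta_j/4}\|h\|_4\qquad\text{for all }h .
\end{equation}
By \eqref{eq:w}, the first term in \eqref{eq:expand} is negligible.

Put $z_{s,\tau}=Q_{j,\tau}y_{i,s}$. Since the two scales commute, $Q_{j,\tau}w_i=R_i((z_{s,\tau})_s)$. The support of $z_{s,\tau}$ is covered by $d_j$ translates of the support of $y_{i,s}$. So $z_{s,\tau}$ is $(i,s)$-sparse, by \eqref{eq:count}. Let
\[
M=2^{0.97\Delta_j},\qquad B_{s,\tau}=\{\E_{i,s}|z_{s,\tau}|^2>M\},
\]
and split $z_{s,\tau}$ into its parts on and off $B_{s,\tau}$. By Lemma \ref{lem:test}(III) and \eqref{eq:holder}, the parts off $B_{s,\tau}$ contribute at most $L^C(M2^{-\Delta_j})^{1/4}$ to \eqref{eq:expand}, which is negligible. By Lemma \ref{lem:test}(II) and Cauchy--Schwarz, the parts on $B_{s,\tau}$ contribute at most
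\[
5a^{-3/2}\sqrt{t\,\Sigma},\qquad\text{where }\ \Sigma=\sum_\tau\avg_s\|\one_{B_{s,\tau}}z_{s,\tau}\|_2^2 .
\]
As $tp=a$, it is enough to prove that $\Sigma\le Cp/\nu$.

The set $B_{s,\tau}$ is a union of cosets of $H_{i,s}$. We claim that it is also sparse at scale $j$. Indeed, since the averaging operators commute, \eqref{eq:bessel} gives
\[
\E_{j,\tau}\one_{B_{s,\tau}}\le\frac1M\,\E_{i,s}\E_{j,\tau}|Q_{j,\tau}y_{i,s}|^2\le\frac{49}M\,\E_{j,\tau}\E_{i,s}|y_{i,s}|^2\le\frac{49\nu}M .
\]
Hence $\mu(B_{s,\tau})\le1/\nu$, and $B_{s,\tau}$ has at most $49\nu d_j/M\le2^{0.07\Delta_j}$ points in each coset of $H_{j,\tau}$.

Let $T_\tau$ consist, in each coset of $H_{j,\tau}$, of $\lfloor k_j\rfloor$ points at which $|Q_{j,\tau}y_i|$ is largest. This set does not depend on $s$. We write
\[
z_{s,\tau}=\one_{T_\tau}Q_{j,\tau}y_i+\one_{T_\tau^c}Q_{j,\tau}y_i-Q_{j,\tau}e_{i,s}
\]
and estimate the three terms on $B_{s,\tau}$ in turn.

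\medskip
\noindent\textbf{First term.} Let $F_\tau=\one_{T_\tau}|Q_{j,\tau}y_i|^2$. By \eqref{eq:rip} and \eqref{eq:bessel},
\[
\int F_\tau\,d\mu\le2p\langle Q_{j,\tau}y_i,y_i\rangle,\qquad\|F_\tau\|_\infty\le49\,d_j\,2^{1.01\Delta_i}\le49\cdot2^{1.02\Delta_i}.
\]
Apply Lemma \ref{lem:blocks} at scale $i$ for each $\tau$, and sum using \eqref{eq:bessel}. Up to a negligible error, we get
\[
\sum_\tau\avg_s\int_{B_{s,\tau}}F_\tau\,d\mu\le\frac{6p}\nu\sum_\tau\langle Q_{j,\tau}y_i,y_i\rangle\le\frac{42p}\nu .
\]

\noindent\textbf{Second term.} Outside $T_\tau$, each value of $|Q_{j,\tau}y_i|^2$ is at most $1/k_j$ times the sum of its values over the same coset of $H_{j,\tau}$. Thus
\[
\|\one_{B_{s,\tau}\setminus T_\tau}Q_{j,\tau}y_i\|_2^2\le\frac{2^{0.07\Delta_j}}{k_j}\|Q_{j,\tau}y_i\|_2^2\le49\cdot2^{-0.03\Delta_j},
\]
which is negligible even after summing over $\tau$.

\medskip
\noindent\textbf{Third term.} Since $B_{s,\tau}$ is $(j,\tau)$-sparse, \eqref{eq:rip}, \eqref{eq:bessel} and \eqref{eq:discard} give
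\[
\sum_\tau\avg_s\|\one_{B_{s,\tau}}Q_{j,\tau}e_{i,s}\|_2^2\le2p\avg_s\sum_\tau\langle Q_{j,\tau}e_{i,s},e_{i,s}\rangle\le\frac{84p}\nu .
\]
Negligible quantities are smaller than $p/\nu$. Hence $\Sigma\le Cp/\nu$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
It remains to show that $\|x_\flat\|_2\ge c\sqrt a$. Put $y=\sum_iy_i$ and $w=\sum_iw_i$. We may assume that $\|y\|_2^2\ge1/2$, as otherwise $\|x_\flat\|_2^2\ge1/2$. By \eqref{eq:w}, Lemma \ref{lem:orth} and the bound $r\le C\log\nu$,
\[
\|w\|_2^2\le1000\sum_i\|w_i\|_2^2+\frac{Cr^2}{a\sqrt\nu}\le\frac Ca .
\]
The support of $y$ has measure at most $2^{-\Delta_0}$, so $|\langle y,w\rangle|\le2^{-\Delta_0/4}rL^3$ is negligible. Therefore
\[
\|x_\flat\|_2\|w\|_2\ge\langle x,w\rangle-\langle y,w\rangle\ge\|y\|_2^2-\frac{6r}\nu-|\langle y,w\rangle|\ge\frac14,
\]
and the proposition follows.
\end{proof}

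\section{Explicit Euclidean sections with bounded distortion}\label{sec:sections}

Proposition \ref{prop:core} rules out concentration on very small sets. We now pass to sets of constant density, at a small cost in the dimension. We use the notion of spread from \cite{GLR}, with a different normalization.

\begin{definition}
A linear isometry $J:\R^n\to\R^m$ is \emph{$(K,\eta)$-spread} if $\|\one_{S^c}Ju\|_2\ge\eta\|u\|_2$ for every $u$ and every set $S$ of at most $m/K$ coordinates.
\end{definition}

\begin{lemma}\label{lem:first}
Let $n$ be larger than an absolute constant, and let $a\in[2/\log n,1/2]$ be a power of two. There is an explicit $(2^{(\log\log n)^7},c\sqrt a)$-spread isometry from $\R^n$ to $\R^m$, with $m\le2n(\log n)^{Ca}$.
\end{lemma}

\begin{proof}
Take $E$ from Proposition \ref{prop:core} with $\nu=\lfloor\log n-(\log\log n)^6\rfloor$. Since $L^r\le2^{C(\log\nu)^5}$, we have $2^\nu\le\dim E\le2^\nu L^r\le n$. Put
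\[
q=\lceil n/\dim E\rceil\le2n/\dim E\le4\cdot2^{(\log\log n)^6}.
\]
The direct sum of $q$ copies of $E$ lies in $\R^m$, where
\[
m=q2^\nu L^r\le2n(1-a)^{-r}\le2n(\log n)^{Ca}.
\]
The Gram--Schmidt process gives an explicit isometry from $\R^n$ into this direct sum.

Let $K=2^{(\log\log n)^7}$ and $|S|\le m/K$. In each copy, the points of $G$ which carry a coordinate from $S$ have measure at most $qL^r/K$. So a unit vector in that copy has squared norm at least $c^2a-2^{\Delta_0}qL^r/K\ge c^2a/2$ outside $S$. Summing over the copies finishes the proof.
\end{proof}

The next step is a form of the expander composition used in \cite{AEL,GLR,GLW}.

\begin{lemma}\label{lem:compose}
There is an absolute constant $C_1$ with the following property. Let $K\ge K'\ge2$, and suppose that $d=\lceil K^{C_1}\rceil\le m$. Let $J:\R^n\to\R^m$ be $(K,\eta)$-spread, and let $J':\R^d\to\R^{d'}$ and $J'':\R^{d'}\to\R^{d''}$ be $(K',\eta')$-spread. From these one can explicitly build a $(2K'^2,\eta\eta'^2)$-spread isometry from $\R^n$ to $\R^{m'}$, with $m'\le4md''/d$.
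\end{lemma}

\begin{proof}
Let $M=\lceil\sqrt{m/d}\,\rceil^2\le4m/d$, and take the $d'$-regular graph of Proposition \ref{prop:exp}. Pad $Ju$ with zeros and cut it into $M$ blocks of length $d$, one for each left vertex. Apply $J'$ to each block, and write the result on the $d'$ edges at that vertex. Finally, at each right vertex, apply $J''$ to the values on its edges. This defines an isometry into $\R^{Md''}$.

Let $S$ be a set of output coordinates of density at most $1/(2K'^2)$. Let $R$ be the set of right vertices at which $S$ has density more than $1/K'$, so that $|R|\le M/(2K')$. Let $T$ be the set of left vertices $v$ with $\pi_R(v)>1/K'$. Since $d'\ge d$, Proposition \ref{prop:exp} gives
\[
|T|\le4K'^2Cd^{-c}|R|\le M/(4K)
\]
if $C_1$ is large. Thus the blocks in $T$ contain at most $m/K$ coordinates, and the other blocks have total norm at least $\eta\|u\|_2$. By the spread of $J'$, the edges which do not end in $R$ carry norm at least $\eta\eta'\|u\|_2$. By the spread of $J''$, the output has norm at least $\eta\eta'^2\|u\|_2$ outside $S$.
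\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first recall a classical isometry from $\R^d$ to $\R^{d'}$, with $d'\le(2d)^4$. Its rows are, up to normalization, the points of a sample space of $d$ four-wise independent signs $\epsilon_l$. As $\E(\sum_l\epsilon_lu_l)^4\le3\|u\|_2^4$, Cauchy--Schwarz shows that it is $(12,2^{-1/2})$-spread. This handles all $n$ below any bound depending on $\vp$, so we may assume that $n$ is large.

Start from Lemma \ref{lem:first}, with $a$ comparable to $\vp$ and small enough that $m\le2n(\log n)^{\vp/2}$. Here $K=2^{(\log\log n)^7}$. Apply Lemma \ref{lem:compose}, taking $J'$ and $J''$ from Lemma \ref{lem:first} with $a=1/2$. Since $\log d\le C(\log\log n)^7$, we have
\[
d''/d\le(\log\log n)^C,\qquad K'\le2^{C(\log\log\log n)^7}.
\]
The result is $(K_1,c\sqrt\vp)$-spread, where $K_1=2K'^2=(\log n)^{o(1)}$.

Now apply Lemma \ref{lem:compose} again, with $K=K_1$ and with the four-wise independent isometries as $J'$ and $J''$. This multiplies the dimension by at most $K_1^C=(\log n)^{o(1)}$. We obtain a $(288,c\sqrt\vp)$-spread isometry from $\R^n$ to $\R^m$, with $m\le n(\log n)^{\vp/2+o(1)}$.

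Let $f_i$ be its rows, multiplied by $\sqrt m$. After the $\lfloor m/288\rfloor$ largest of the numbers $|\langle f_i,u\rangle|$ are removed, the squares of the others still add up to at least $c^2\vp m\|u\|_2^2$. So the largest remaining number is at least $c\sqrt\vp\|u\|_2$, which proves \eqref{eq:main}.
\end{proof}

\section{Explicit declipping, unlimited sampling and phase retrieval}\label{sec:recovery}

\subsection{Declipping and unlimited sampling}
We reduce both problems to the plane.

\begin{lemma}\label{lem:planes}
There is an absolute constant $\Lambda\ge1$ with the following property. For $\vp\in(0,1)$ and $n\ge2$ there are explicit linear maps $P_1,\dots,P_N:\R^n\to\R^2$, with $N\le C_\vp\, n(\log n)^\vp$ and $P_iP_i^*=nI$, such that for all $u,w\in\R^n$ at least $cN$ indices satisfy
\begin{equation}\label{eq:planes}
\|P_iu\|_2\le\Lambda\|u\|_2,\qquad\|P_iw\|_2\ge c\sqrt\vp\,\|w\|_2 .
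\end{equation}
\end{lemma}

\begin{proof}
Replace the vectors $f_1,\dots,f_m$ of Theorem \ref{thm:main} by close rational approximations. The second part of \eqref{eq:main} persists with a smaller $c$, and $\sum_i\langle f_i,u\rangle^2\le4m\|u\|_2^2$. Taking the trace, we see that at most $m/576$ of the vectors are longer than $48\sqrt n$. We discard these.

For each remaining $i$, let $j\equiv i\pmod n$. Let $g_i^\pm$ be the vector $f_i\pm96\sqrt n\,e_j$, rescaled to have length $\sqrt n$. Then
\[
\max_\pm|\langle g_i^\pm,w\rangle|\ge\frac{|\langle f_i,w\rangle|}{144},\qquad
|\langle g_i^\pm,u\rangle|\le|\langle f_i,u\rangle|+2\sqrt n\,|u_j| .
\]
Each $g_i^\pm$ is the first row of one of our maps. The second row is a vector of length $\sqrt n$ which is orthogonal to it and lies in the span of $e_j$ and $e_{j+1}$, with indices taken modulo $n$.

We have $m\le N\le2m$, and at least $m/576$ of the maps satisfy the second inequality in \eqref{eq:planes}. Each $j$ arises from at most $2m/n$ values of $i$, so $\sum_i\|P_iu\|_2^2\le Cm\|u\|_2^2$. By Markov's inequality, the first inequality in \eqref{eq:planes} fails for at most $m/1152$ maps if $\Lambda$ is large.
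\end{proof}

Note that $P_i^*\phi\in\sqrt n\,\Sph^{n-1}$ for every unit vector $\phi\in\R^2$.

\begin{proof}[Proof of Theorem \ref{thm:clip}]
Let $q=\lceil7\Lambda/\lambda\rceil$ and $\phi_k=(\cos(\pi k/q),\sin(\pi k/q))$. Our vectors are the $P_i^*\phi_k$, for $1\le i\le N$ and $0\le k<q$.

Fix $u,v\in\B_{\R^n}$, put $w=u-v$, and let $i$ satisfy \eqref{eq:planes}. The lines spanned by the $\phi_k$ are equally spaced. Choose two consecutive ones which enclose a line orthogonal to $P_iu$. Both satisfy
\[
|\langle\phi_k,P_iu\rangle|\le\pi\Lambda/q\le\lambda/2 .
\]
One of the two makes an angle of at least $\pi/(2q)$ with a given line orthogonal to $P_iw$. For this one,
\[
|\langle\phi_k,P_iw\rangle|\ge\|P_iw\|_2/q\ge c\sqrt\vp\,\lambda\|w\|_2 .
\]
As in \cite[Lemma 4.1]{AFRT}, we use that $|\Phi_\lambda(s)-\Phi_\lambda(s')|\ge\min\{|s-s'|,\lambda/2\}$ when $|s|\le\lambda/2$. Since $\|w\|_2\le2$, the clipped measurements of $u$ and $v$ against $P_i^*\phi_k$ differ by at least $c\sqrt\vp\lambda\|w\|_2$. This happens for a proportion at least $c\lambda$ of our vectors, and the theorem follows.
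\end{proof}

\begin{remark}\label{rmk:lambda}
Suppose that $x_1,\dots,x_m\in\sqrt n\,\Sph^{n-1}$, and that the clipped measurements determine every point of $\B_{\R^n}$. If $\|u\|_2=1/2$, then the $x_i$ with $|\langle x_i,u\rangle|\le\lambda$ span $\R^n$, since otherwise a small perturbation of $u$ would go undetected. On average over such $u$, there are at most $C\lambda m$ of these vectors. Hence $m\ge cn/\lambda$.
\end{remark}

\begin{remark}\label{rmk:converse}
Removing the factor $(\log n)^\vp$ from Theorem \ref{thm:clip} is equivalent to constructing explicit Euclidean sections of proportional dimension. One direction is the proof above, with different constants. For the other, take $v=0$ and use $\Phi_\lambda(s)^2\le\lambda|s|$. This gives a dimension-free lower bound on $\frac1m\sum_i|\langle x_i,u\rangle|$ for unit vectors $u$. The matrix $\frac1m\sum_ix_ix_i^*$ has trace $n$, so a matching upper bound holds on a subspace of dimension at least $n/2$.
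\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:fold}]
Let $O$ be a rotation of $\R^2$ with $\|e_1-Oe_1\|_2=\lambda/(2\Lambda)$. Our vectors are the $P_i^*\phi$, for $1\le i\le N$ and $\phi\in\{e_1,e_2,Oe_1,Oe_2\}$. Write $\rho(s)=\dist(s,2\lambda\Z)$, so that $|\mathcal M_\lambda(s)-\mathcal M_\lambda(s')|\ge\rho(s-s')$.

Put $w=u-v$, and apply Lemma \ref{lem:planes} to the pair $(w,w)$. For at least $cN$ indices, the vector $z=P_iw$ satisfies $c\sqrt\vp\|w\|_2\le\|z\|_2\le2\Lambda$. For $l=1,2$ we then have $|\langle e_l-Oe_l,z\rangle|\le\lambda$, and so
\[
\rho(\langle e_l,z\rangle)+\rho(\langle Oe_l,z\rangle)\ge\rho(\langle e_l-Oe_l,z\rangle)=|\langle e_l-Oe_l,z\rangle| .
\]
The two vectors $e_l-Oe_l$ are orthogonal and have length $\lambda/(2\Lambda)$. Hence $\sum_\phi\rho(\langle\phi,z\rangle)^2\ge c\vp\lambda^2\|w\|_2^2$. Summing over these indices finishes the proof.
\end{proof}

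\subsection{Phase retrieval}
Here we reduce to a space whose dimension depends only on $\vp$. Expanders and polarization were used for phase retrieval in \cite{ABFM}, starting from a random frame.

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Take the vectors of Theorem \ref{thm:main}, and add zero vectors until their number $M$ is a perfect square, with $M\le4m$. Let $\alpha=c\sqrt\vp$ be the constant in \eqref{eq:main}, and let $\delta=1/2304$. Consider the graph of Proposition \ref{prop:exp}, with a degree $d=d(\vp)$ to be chosen. For each left vertex $i$, let $P_i$ be the real $d\times n$ matrix whose rows are the $f_j$, as $j$ runs over the neighbours of $i$.

Let $V\subseteq\R^n$ be a subspace of dimension at most $4$, with orthogonal projection $\Pi$. Since $\sum_j\|\Pi f_j\|_2^2\le4M$, at most $\delta M$ indices have $\|\Pi f_j\|_2>96$. So, for each unit vector $z\in V$, the set
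\[
R_z=\{j:\ |\langle f_j,z\rangle|\ge\alpha,\ \|\Pi f_j\|_2\le96\}
\]
has at least $\delta M$ elements. By Proposition \ref{prop:exp}, at most $Cd^{-c}M/\delta$ left vertices have no neighbour in $R_z$.

Let $z$ run over an $(\alpha/192)$-net of the unit sphere of $V$, of size at most $(C/\alpha)^4$. If $d$ is large enough in terms of $\vp$, then at least half of the left vertices have a neighbour in every such $R_z$. For these vertices,
\begin{equation}\label{eq:local}
\|P_iw\|_2\ge\frac\alpha2\|w\|_2
\end{equation}
for all $w\in V$. As $P_i$ is real, \eqref{eq:local} also holds on the complex span of $V$. Taking $V$ to be the span of the real and imaginary parts of $u$ and $v$, we conclude that $D(P_iu,P_iv)\ge\frac\alpha2D(u,v)$ for at least half of the indices $i$.

Let $\Psi\subseteq\mathbf K^d$ consist of the vectors $e_k$ and $e_k+e_l$, together with $e_k+\sqrt{-1}\,e_l$ if $\mathbf K=\C$. By polarization, $\Psi$ does phase retrieval. In finite dimensions, every frame which does phase retrieval satisfies a lower Lipschitz bound with respect to $D$ \cite[Proposition 1.4]{CCD}. For $\Psi$, this bound depends only on $d$. Hence the vectors $P_i^*\psi$, for $1\le i\le M$ and $\psi\in\Psi$, satisfy the lower bound of the theorem. The upper bound follows from the triangle inequality and the estimate $\sum_i\|P_iw\|_2^2\le dM\|w\|_2^2$.
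\end{proof}

\end{document}
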